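# Three-neighbour bootstrap percolation on the high-dimensional hypercube

Claude

*Autonomous unpublished manuscript*

**Abstract.** In random $r$-neighbour bootstrap percolation, each vertex of a graph starts out infected independently with probability $p$, and every vertex with at least $r$ infected neighbours becomes infected. For the hypercube $Q^n$ and fixed $r\ge3$, the logarithm of the critical probability was known only up to a constant factor. We determine the constant for $r=3$:
$$p_c(Q^n,3)=2^{-(1+o(1))(7200n/187)^{1/4}}.$$
It is attained by a droplet that gains three dimensions at a time, then two, and finally one. The matching lower bound combines the polynomial method with generic rigidity and an encoding argument on many scales.

## 1. Introduction and results

### 1.1. Motivation

Bootstrap percolation goes back to work of Chalupa, Leath and Reich [7] on disordered magnets. In the $r$-neighbour process some vertices of a graph are infected at the start, and afterwards every vertex with at least $r$ infected neighbours becomes infected. The graph *percolates* if the infection reaches every vertex. When the initial infections are independent and have probability $p$, the *critical probability* $p_c$ is the least $p$ for which percolation has probability at least $1/2$.

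On grids of fixed dimension the theory developed in two stages. The order of $p_c$ was found by Aizenman and Lebowitz [1] for $r=2$, and by Cerf and Cirillo [6] for $r=3$ in three dimensions. The leading constants, which require finding the cheapest way for a droplet to grow, came later: see Holroyd [11], Balogh, Bollobás and Morris [4], and Balogh, Bollobás, Duminil-Copin and Morris [3].

For the hypercube, Balogh and Bollobás [2] proved that $p_c(Q^n,2)=\Theta(n^{-2}2^{-2\sqrt n})$. This was sharpened by Balogh, Bollobás and Morris [5] and extended to Hamming graphs by Kang, Missethan and Schmid [13], who singled out $r=3$ as an open problem even for the hypercube. It was conjectured in [5] that
$$p_c(Q^n,r)=\exp\big(-\Theta(n^{1/2^{r-1}})\big)$$
for fixed $r$, and Chen and Yang [8] recently proved this. Their theorem leaves the constant in the exponent undetermined for every $r\geq3$. We find it for $r=3$.

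### 1.2. Main result and key proof techniques

We write *whp* for "with probability tending to one as $n\to\infty$".

**Theorem 1.1.** *Let $\alpha=(7200/187)^{1/4}\approx2.491$, and consider random $3$-neighbour bootstrap percolation on $Q^n$.*

*(a) For every fixed $\xi>0$, if $p\le2^{-(\alpha+\xi)n^{1/4}}$, then whp $Q^n$ does not percolate.*

*(b) There is a constant $c_0$ such that, if $p\ge c_0\,2^{-\alpha n^{1/4}}$, then whp $Q^n$ percolates.*

To explain the constant, write $p=2^{-L}$. An infected subcube of dimension $xL^2$ gains $k$ dimensions if a suitable local configuration appears beside it. The best configuration has probability about $2^{-f(k)L^2}$, where
$$f(1)=\tfrac14,\qquad f(2)=\tfrac{11}{30},\qquad f(k)=\tfrac k6\quad(k\ge3),$$
and it has about $2^{xL^2}$ possible locations. One dimension therefore costs $g(x)L^2$ bits, where
$$g(x)=\max\Big\{0,\ \min_{k\ge1}\frac{f(k)-x}{k}\Big\}.$$
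The minimum is attained by $k=3$ on $[0,\frac1{10}]$, by $k=2$ on $[\frac1{10},\frac2{15}]$ and by $k=1$ on $[\frac2{15},\frac14]$. Hence
$$\int_0^{1/4}g(x)\,dx=\frac{108+30+49}{7200}=\frac{187}{7200}.\tag{1.1}$$
The threshold is where the total cost $\frac{187}{7200}L^4$ equals $n$. Growth by one dimension at a time would give only the constant $32^{1/4}\approx2.378$.

Part (a) is the harder half. Sets closed under the $3$-neighbour rule need not resemble subcubes, and one initial infection can be useful several times.

We use the polynomials of Hambardzumyan, Hatami and Qian [10], who simplified the extremal bounds of Morrison and Noel [14]. For each scale $s<L$ we restrict these polynomials to an ideal generated by $s$ generic linear forms. The resulting rank is a version of the rank in $s$-dimensional rigidity theory, which Kalai [12] applied to weak saturation. Our main structural result, Lemma 3.2, says that an infected set can be enlarged, at negligible cost in rank, until at most about $2^s$ healthy vertices have two infected neighbours. Initial infections near these vertices can be described with about $s$ bits. We produce such descriptions at all scales and keep the cheapest, as in Kruskal's algorithm.

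### 1.3. Outline of the paper

Section 2 collects the combinatorial and algebraic tools. Sections 3 and 4 prove the two parts of Theorem 1.1, using auxiliary results that are proved in Sections 5 and 6. Section 7 lists open problems.

## 2. Preliminaries

### 2.1. Notation and terminology

Vertices of $Q^n=\{0,1\}^n$ are added modulo two, and $e_1,\dots,e_n$ are the unit vectors. Coordinates are also called *directions*, and $\operatorname{dir}(Y)$ is the set of those that are not constant on $Y$. Distances and diameters are measured in $Q^n$.

We write $[Y]$ and $[Y]_2$ for the closures of $Y$ under the $3$- and $2$-neighbour rules, and call $X$ *closed* if $[X]=X$. For closed $X$, let $T(X)$ be the set of vertices outside $X$ with exactly two neighbours in $X$. The initially infected set is $A$, and its elements are *seeds*.

Logarithms have base two, and $L=\log(1/p)$. By monotonicity we may assume $L=\Theta(n^{1/4})$. Ignoring rounding, put
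$$\omega=L^{0.01},\qquad K=L/\omega,\qquad J=L^{1.1},\qquad \Delta=L^{1.2},\qquad R=L^2/\omega^2 .$$
Fix a small $\delta>0$, and then a much smaller $\varepsilon>0$ with $1/\varepsilon\in\mathbb N$. In the proof of part (a), implicit constants may depend on $\delta$ and $\varepsilon$, except in $O(\varepsilon)$. A *scale* is a number $s\in\{\varepsilon L,2\varepsilon L,\dots,(1-3\varepsilon)L\}$. Put $\sigma_s=s+\varepsilon L$ and $\sigma_*=(1-\varepsilon)L$.

### 2.2. Deterministic bootstrap percolation on the hypercube

The set $[C]_2$ is obtained from the points of $C$ by repeatedly replacing two subcubes at distance at most two with the smallest subcube containing both [1, 2]. So it is a union of subcubes at pairwise distance at least three, and a subcube built from $j$ points has dimension at most $2(j-1)$.

A *clump* is a set of $K$ vertices with diameter at most $5K$. If $C$ contains no clump, then all subcubes of $[C]_2$ have dimension less than $2K$, because the first subcube to reach dimension $2K$ would contain a clump.

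Let $B$ be a subcube or empty, and put $Z_B(C)=[B\cup C]\setminus B$. A vertex outside $B$ has at most one neighbour in $B$, so $Z_B(C)\subseteq[C\setminus B]_2$.

**Definition 2.1.** Let $C$ have diameter at most $5J$. A *$\sigma$-exploration of $C$ over $B$* starts with a one-element set $C'\subseteq C$. While $|Z_B(C')|\le2^\sigma$, it adds to $C'$ either an element of $C\setminus(B\cup C')$ within distance $3K$ of $Z_B(C')$, or a clump in $C\setminus(B\cup C')$. It becomes *critical* if $|Z_B(C')|>2^\sigma$. Otherwise it is *exhausted* once nothing can be added.

An exhausted exploration satisfies
$$Z_B(C)\subseteq Z_B(C')\cup[C\setminus(B\cup C')]_2.\tag{2.1}$$
Indeed, the subcubes of the last set have dimension less than $2K$ and distance more than $K$ from $Z_B(C')$. So the union of $B$ with the right-hand side is closed.

**Definition 2.2.** A *landscape* is a triple $(X,G,\Sigma)$ such that $X$ is closed, $G\subseteq X$ is a union of subcubes at pairwise distance more than $\Delta$, $T(X)\subseteq\Sigma$, and every vertex of $X\setminus G$ is within distance $2R$ of $\Sigma$.

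**Lemma 2.3.** *Let $(X,G,\Sigma)$ be a landscape, $A'\subseteq Q^n$ and $\sigma\ge2K$. Then one of the following holds.*

- *(I) A vertex of $A'\setminus X$ is within distance $3K$ of $\Sigma$.*
- *(II) A clump in $A'\setminus X$ is within distance $3R$ of $\Sigma$.*
- *(III) A $\sigma$-exploration over $B$ reaches a set $C\subseteq A'\setminus X$ with $J\le|C|\le2J$.*
- *(IV) A $\sigma$-exploration over $B$ becomes critical with a set $C\subseteq A'\setminus X$ with $|C|\le2J$.*
- *(V) Every component of $[X\cup A']\setminus X$ meets $A'$, has at most $2^\sigma$ vertices and has diameter at most $2J$.*

*In (III) and (IV), $B$ is empty or is a component of $G$ within distance $5J$ of every element of $C$.*

*Proof.* Suppose (I)–(IV) fail. Add the vertices of $[X\cup A']\setminus X$ one at a time, in an order of infection. We show inductively that every component of the added set has the properties in (V) and has distance at least two from $\Sigma$.

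An added vertex outside $A'$ has an earlier added neighbour, as $X$ is closed. So it is not in $T(X)$, and it has at most one neighbour in $X$. Thus the component $Z$ of the newest vertex lies in $[A'\cap Z]_2$. Its diameter is at most $4J+2$.

Suppose $Z$ is within distance $2R+1$ of $\Sigma$. Since (II) fails, $Z$ lies in a subcube of dimension less than $2K$. Since (I) fails, its distance from $\Sigma$ exceeds $K$.

Otherwise, any neighbours of $Z$ in $X$ lie in one component $B$ of $G$; take $B=\emptyset$ if there are none. Then $Z\subseteq Z_B(A'\cap Z)$. An exploration of $A'\cap Z$ over $B$ must be exhausted with $|C'|<J$. By (2.1), $Z$ lies in $Z_B(C')\subseteq[C']_2$ or in a subcube of dimension less than $2K$. Both cases give the required bounds. ∎

### 2.3. An algebraic view on the bootstrap percolation process

Following [10], a *section of degree $j$* on $Y\subseteq Q^n$ assigns to each $x\in Y$ a polynomial in $t$ of degree at most $j$. The polynomials at the two ends of an edge in direction $i$ must agree at $t=i$. Counting roots shows that
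$$\text{a section of degree $j$ that vanishes at $j+1$ neighbours of $x$ vanishes at $x$.}\tag{2.2}$$

Let $U=\mathbb R^2\oplus\mathbb R^n$, let $b_1,\dots,b_n$ be the standard basis of the second summand, and let $\mathbb R^S=\operatorname{span}\{b_i:i\in S\}$. Put
$$\ell_x(t)=\big(1,t;\ x_1(t-1),\dots,x_n(t-n)\big),\qquad \Lambda(Y)=\operatorname{span}\{\ell_y(t):y\in Y,\ t\in\mathbb R\}.$$
Evaluating a linear or quadratic form at $\ell_x$ gives a section of degree one or two.

For $Y\neq\emptyset$, the space $\Lambda(Y)\cap\mathbb R^n$ has codimension two in $\Lambda(Y)$. It lies in $\mathbb R^{\operatorname{dir}(Y)}$, with equality if $Y$ is connected. For fixed $t\notin[n]$, the points $\ell_y(t)$ with $y\in Y$ are distinct and take at most two values in each coordinate. So their differences span a space of dimension at least $\log|Y|$.

We identify quadratic forms with symmetric bilinear forms. Let $\mathcal D(Y)$ be the space of forms $q$ on $U$ with $q(b_i,b_i)=0$ for all $i$ and $q(\ell_y,\ell_y)\equiv0$ for all $y\in Y$. By (2.2), $\mathcal D([Y])=\mathcal D(Y)$. A further vertex imposes at most three linear conditions, and at most two if it has a neighbour in $Y$. Expanding $q$ along an edge gives
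$$q(b_i,\ell_x)\equiv0\qquad\text{if }q\in\mathcal D(Y)\text{ and }x,x+e_i\in Y.\tag{2.3}$$
Hence, for a subcube $B$, the forms in $\mathcal D(B)$ vanish identically on $\Lambda(B)$.

Fix linear forms $\theta_1,\theta_2,\ldots\in U^*$ whose coefficients are algebraically independent over $\mathbb Q$. For a scale $s$, let
$$I_s=\Big\{\sum_{a\le s}\theta_a\lambda_a:\lambda_a\in U^*\Big\}.$$
Below, $\mathcal D\subseteq\mathcal D(\emptyset)$ and $V,V'\subseteq U$ are *rational* subspaces, meaning that they are defined over $\mathbb Q$. We call $V$ *null* for $\mathcal D$ if all forms in $\mathcal D$ vanish on $V$, and *rigid* if all forms in $\mathcal D\cap I_s$ do.

For $F\subseteq Q^n$, let $\rho_F(\mathcal D)$ be the codimension of $\mathcal D\cap\mathcal D(F)\cap I_s$ in $\mathcal D(F)\cap I_s$, and put $\rho=\rho_\emptyset$. Then $\rho_F$ is subadditive under intersections, and for $\mathcal D'\subseteq\mathcal D$,
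$$\rho(\mathcal D)\le\rho_F(\mathcal D)+3|F|,\qquad \rho_F(\mathcal D')-\rho_F(\mathcal D)\le\rho(\mathcal D')-\rho(\mathcal D).\tag{2.4}$$
To *make $V$ null* is to replace $\mathcal D$ by the subspace of its forms that vanish on $V$. The *cost* is the increase in $\rho$, which is zero if $V$ is rigid and is always at most $s\dim V$.

**Lemma 2.4.** *Let $V$ be rigid, with $\dim V\ge s$. Call a rational vector $v$* attached *to $V$ if there is $V'\subseteq V$ with $\dim V'\geq s$ and $q(v,V')=0$ for all $q\in\mathcal D\cap I_s$.*

*(a) The span of $V$ and any attached vectors is rigid. In particular, two rigid spaces meeting in dimension at least $s$ have a rigid sum.*

*(b) For any $V'$, making $V+V'$ null costs at most $s\dim V'$, and at most $s^2$ if $V'$ is rigid.*

*(c) We have $\rho(\mathcal D)\ge(s-1)(\dim V-2)-s^2$.*

*Proof.* Regard $\theta=(\theta_a)_{a\le s}$ and $\lambda=(\lambda_a)_{a\le s}$ as maps $U\to\mathbb R^s$. The map $\theta$ is onto on every rational space of dimension at least $s$. So $q=\theta\cdot\lambda$ vanishes on $V$ exactly when $\lambda=M\theta$ on $V$ for a skew-symmetric matrix $M$. Subtracting $M\theta$, each $q\in\mathcal D\cap I_s$ has a unique representation with $\lambda|_V=0$.

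An attached vector then satisfies $\lambda(v)=0$, which gives (a). For (b), impose $\lambda|_{V'}=0$. If $V'$ is rigid, it suffices to impose this on $\min\{s,\dim V'\}$ independent rational vectors.

For (c), choose $S$ with $|S|=\dim V-2$ such that $V$ projects onto $\mathbb R^S$. Consider the maps $\lambda$ that depend only on the coordinates in $S$ and satisfy $\lambda(b_i)\perp\theta(b_i)$. They form a space of dimension $(s-1)|S|$ and give forms in $\mathcal D(\emptyset)$. Those whose form vanishes on $V$ make up a subspace of dimension at most $\binom s2$. ∎

## 3. The lower threshold: Proof of Theorem 1.1(a)

We show that a percolating set contains $O(L^3)$ seeds with so short a description that whp no such seeds exist. The proofs of Lemmas 3.2–3.4 are deferred to Section 5.

### 3.1. States

**Definition 3.1.** A *state* at scale $s$ is a tuple $(\mathcal D,G,W,X)$ with $G\subseteq W\subseteq X\subseteq Q^n$ and $\mathcal D\subseteq\mathcal D(X)$, such that either $G=\emptyset$, or $\Lambda(G)$ is null and has dimension at least $s$. An *extension* is a state obtained by shrinking $\mathcal D$ and enlarging the three sets, not necessarily strictly.

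Given a state, put $\mathcal D_i=\{q(b_i,\cdot):q\in\mathcal D\}$. Let $\mathcal F$ be the span of the polynomial-valued functions
$$x\mapsto u(\ell_x)\quad(u\in U^*),\qquad\qquad x\mapsto x_i\,u(\ell_x)\quad(i\in[n],\ u\in\mathcal D_i).$$
Let $\mathcal F_2$ be the span of the products $u(\ell_x)\phi(x)$ with $u\in U^*$ and $\phi\in\mathcal F$. By (2.3), these are sections of degree one and two on every $Y$ with $\mathcal D\subseteq\mathcal D(Y)$. Put
$$\mu=\dim\mathcal F|_W-\dim\mathcal F|_G,\qquad\nu=\dim\mathcal F_2|_X-\dim\mathcal F_2|_W.$$
Thus $\mu$ is the rank on $W$ of the functions in $\mathcal F$ that vanish on $G$, and similarly for $\nu$.

If $G\ne\emptyset$, let $H$ be the set of $i$ for which $\Lambda(G)+\mathbb Rb_i$ is null. Let $\Xi$ be the space of functions on $G$ spanned by $1$ and the $x_i$ with $i\notin H$, and put $z=1+\dim\Xi$. If $G=\emptyset$, put $H=\emptyset$ and $z=0$. The *potential* is
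$$\Pi_F=\rho_F(\mathcal D)+\frac{L^3}{\omega^6}\,z+\frac{L}{\omega^3}\,\mu+\frac1\omega\,\nu,\qquad \Pi=\Pi_\emptyset .$$
The last three terms pay for exceptional steps in the proof of the next lemma. None of them increases when $\mathcal D$ shrinks.

A state is *tame* if

- $X$ is closed and $|T(X)|\le2^{\sigma_s}$;
- $G$ is a union of subcubes with direction set $H$, at pairwise distance more than $\Delta$;
- every subcube of $X$ of dimension at least $R$ lies in $G$.

**Lemma 3.2.** *Suppose a state has $\Pi=O(L^3)$ and its set $X$ has $O(L^3)$ components. Then it has a tame extension, with no larger $\Pi$, in which every component of the new set $X$ meets the old one.*

The next two lemmas concern critical explorations.

**Lemma 3.3.** *Let $B$ be a subcube or empty, $|C|\le2J$ and $|Z_B(C)|>2^{\sigma_s}$. Then $B$ is a subcube of dimension at least $s$, and for some $i\notin\operatorname{dir}(B)$ the space $\Lambda(B)+\mathbb Rb_i$ is rigid for $\mathcal D(B\cup C)$.*

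**Lemma 3.4.** *Suppose in addition that $B$ has codimension two. Give weight $2$ to the elements of $C$ at distance one from $B$. Give an element at distance two weight $3/2$ if another element of $C$ is within distance $2K$ of it, and weight $1$ otherwise. Then the total weight is at least $s$.*

We build states by three operations. Each is followed by an application of Lemma 3.2, which by (2.4) increases no $\Pi_F$.

- To *insert* a set $C$ of seeds, add it to $X$ and intersect $\mathcal D$ with $\mathcal D(C)$. New states arise by inserting into $(\mathcal D(\emptyset),\emptyset,\emptyset,\emptyset)$. If $C\subseteq F$, then $\Pi_F$ increases by at most $3|C|/\omega$.
- To *absorb* a direction $i$, when $G\neq\emptyset$, make $\Lambda(G)+\mathbb Rb_i$ null. Then $\Pi_F$ increases by at most $s$. Call $C$ a *certificate* if $\Lambda(B)+\mathbb Rb_i$ is rigid for $\mathcal D(B\cup C)$ for some subcube $B\subseteq G$ of dimension at least $s$. If $F$ contains a certificate, then $\Pi_F$ does not increase, by Lemma 2.4(a).
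- To *merge* two states, intersect their spaces $\mathcal D$, unite the corresponding sets, and make the new $\Lambda(G)$ null. The new $\Pi_F$ is at most the sum of the old ones. Indeed, all four terms are subadditive. If both sets $G$ are non-empty, then $z\le z_1+z_2-1$, which pays the cost of at most $s^2$.

A translation of $Q^n$ acts on $U$ by a rational automorphism sending each $b_i$ to $\pm b_i$. It preserves all these notions, since they do not depend on the choice of generic forms. We choose tame extensions by a fixed rule, after translating the first inserted seed to the origin. The operations then commute with translations.

For a state built in this way, let $\Sigma$ consist of $T(X)$ and the inserted seeds. Then $(X,G,\Sigma)$ is a landscape. To see this, take a maximal subcube $B\subseteq X$ through a vertex of $X\setminus G$; it has dimension less than $R$. If $B$ is a component of $X$, it contains an inserted seed. Otherwise some $B+e_i$ with $i\notin\operatorname{dir}(B)$ meets $X$ without lying in it, and so meets $T(X)$.

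No seed will be inserted twice at one scale. Suppose $F$ has size $O(L^3)$ and contains all inserted seeds of a state, together with certificates for all but $k=o(L^3)$ of its absorptions. Then $\Pi_F\le3|F|/\omega+sk$. By (2.4) and Lemma 2.4(c),
$$\Pi\le4|F|+sk,\qquad \log|G|\le\dim\Lambda(G)\le\frac{3|F|}s+k+o(L^2).\tag{3.1}$$
There will always be such an $F$ with $k=0$. So Lemma 3.2 applies throughout, and both $|H|$ and $\log|X|$ are $O(L^2)$.

### 3.2. Growing a witness

A *colony* consists of a set $A^*\subseteq A$ and, for each scale, a family of states. We *stabilise* it at scale $s$ by repeating the following step.

If the sets $X$ of two states are within distance $\Delta$, merge the states. Otherwise the unions $(X_s,G_s,\Sigma_s)$ over the states form a landscape, and we apply Lemma 2.3 with $A^*$ and $\sigma_s$.

- In cases (I) and (II), insert the seed or clump into a state whose $\Sigma$ it is near.
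- In case (III), insert $C$ into a new state.
- In case (IV), the state containing $B$ absorbs the direction given by Lemma 3.3, with certificate $C$.
- In case (V), stop.

For a colony stabilised at every scale, put $\hat X_s=[X_s\cup A^*]$ and
$$X_*=\bigcap_s\hat X_s,\qquad G_*=\bigcap_sG_s,\qquad\Sigma_*=A^*\cup\bigcup_s\big(\Sigma_s\cup T(\hat X_s)\big).$$
By (V), this is a landscape with $|\Sigma_*|\le2^{\sigma_*}$ and $\log|X_*|=O(L^2)$.

Now suppose that $A$ percolates. Start with no colonies and repeat the following step, stabilising after each repetition.

If the sets $X_*$ of two colonies are within distance $\Delta$, unite the colonies by pooling their seeds and states. Otherwise the union of their landscapes is a landscape, and we apply Lemma 2.3 with $A$ and $\sigma_*$.

- In cases (I) and (II), add the seed or clump to the set $A^*$ of a colony whose $\Sigma_*$ it is near.
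- In case (III), found a new colony with $A^*=C$.
- In case (IV), choose $i\notin\operatorname{dir}(B)$ such that at least $2^{\sigma_*}/n$ vertices of $Z_B(C)$ differ from $B$ in direction $i$. In the colony containing $B$, absorb $i$ at every scale into the state containing $B$. We refer to $(B,C,i)$ as a *call*. The set $C$ is not added to $A^*$.

Case (V) cannot occur. The union of the sets $X_*$ is a proper closed subset of $Q^n$. So its complement has minimum degree at least $n-2$, and each of its components has at least $2^{n-2}$ vertices.

Each call has a certificate $C^s\subseteq C$ at every scale $s$, obtained as follows. Run a $\sigma_s$-exploration of $C$ over $B$. Whenever it becomes critical, enlarge the subcube by the least direction satisfying the conclusion of Lemma 3.3, and continue. Let $C^s$ and $B'$ be the explored set and the subcube at exhaustion. By induction, $\Lambda(B')$ is rigid for $\mathcal D(B\cup C^s)$. By (2.1),
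$$|Z_{B'}(C)|\le2^{\sigma_s}+2J\cdot2^{2K}<2^{\sigma_*}/n,\tag{3.2}$$
so $i\in\operatorname{dir}(B')$, as required.

Let $N$ be the number of seeds that lie in the set $A^*$ of a colony or in one of its calls. We stop as soon as some colony satisfies
$$N\ge\frac{3L^3}{\delta\varepsilon}\qquad\text{or}\qquad\log|G_*|\ge\Big(\frac14-\delta\Big)L^2.\tag{3.3}$$
This must happen, since every step adds a seed, enlarges some $H$, or merges two objects. Up to that time $N=O(L^3)$. From now on we consider only the final colony and its history.

At each scale,
$$\text{directions are added to the sets $H$ only $O(L^{2.1})$ times in total.}\tag{3.4}$$
Indeed, a state in which $G$ first becomes non-empty has had no absorptions. By (3.1) it has at least $L^3/(2\omega^6)$ inserted seeds, so there are $O(\omega^6)$ such states. Along the line of descent from each of them, $H$ only grows and has size $O(L^2)$. In particular, case (IV) occurs $O(L^{2.1})$ times.

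Two calls are *adjacent* if their sets $C$ meet. The components of this graph are *cells*. A cell is *lonely* if it has at most $\omega$ calls and none of its seeds lies in $A^*$.

**Claim 3.5.** *Let $(B_1,C_1,i_1),\dots,(B_k,C_k,i_k)$ be a connected family of $k\le\omega$ calls, in chronological order. Then $B_1$ lies in a subcube $B^+$ of codimension $k$ whose fixed directions are $i_1,\dots,i_k$. Let $n_1$ and $n_2$ count the seeds of $C_1^s\cup\dots\cup C_k^s$ at distance one and at least two from $B^+$. Then $2n_1+3n_2\ge k(s-1)$.*

*Proof.* The subcubes $B_a$ are pairwise within distance $5J(\omega+2)\le\Delta$, and the union of the sets $G_*$ only grows. So $B_{a+1}\supseteq B_a\cup(B_a+e_{i_a})$, which gives the first assertion.

By Lemma 2.4(a) and induction on $a$, the space $\Lambda(B^+)+\mathbb R^{\{i_1,\dots,i_a\}}$ is rigid for $\mathcal D(B^+\cup C_1^s\cup\dots\cup C_k^s)$. For $a=k$ this space is $U$. So at most $2n_1+3n_2$ conditions reduce $\mathcal D(B^+)\cap I_s$ to zero. But this space has dimension at least $k(s-1)$: take $\lambda$ vanishing on $\Lambda(B^+)$, with $\lambda(b_{i_a})\perp\theta(b_{i_a})$. ∎

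For each lonely cell with two calls and each scale $s$, we also run a $\sigma_s$-exploration of $C_1$ over $B^+$. As in (3.2), it cannot be exhausted. So it becomes critical, with an explored set $\tilde C^s$.

### 3.3. Counting witnesses

Label the $N$ seeds. We describe them by a binary *record* and a sequence of *links*. A link of *cost* $c$ joins two seeds whose difference lies in a list of at most $2^c$ candidates. This list must be computable from the record and the differences along earlier links.

The record contains the sequence of all steps, the labels involved, the absorbed directions and the additions to the sets $H$. For each exploration it also gives the at most $5J$ directions in which its first seed differs from its subcube. The links come in the following order.

1. *Short links* form a spanning forest for the relation of being within distance $2K$ in one lonely cell. They cost $o(L)$.

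2. For each scale $s$, in increasing order, come the *links of scale $s$*, taken chronologically. They cost $\sigma_s+o(L)$.
   - In a $\sigma_s$-exploration, link every seed to the first. There are at most $2^{\sigma_s}(n+1)^{5K}$ candidates, except for the first seed of a clump. We record its offset, using $O(J\log n)$ bits.
   - In cases (I) and (II), link each inserted seed to the first seed of its state. Earlier links determine the state up to translation, so there are $2^{\sigma_s+o(L)}$ candidates, again except for the first seed of a clump. We record its index among the vertices within distance $4R$ of $\Sigma$, using $O(R\log n)$ bits.
   - In a merge, link the first seeds of the two states. We record the index of a vertex in each set $X$ and an offset of weight at most $\Delta$ between these vertices, using $O(L^2)$ bits.

3. The same three kinds of link are used for $\sigma_*$-explorations, additions to $A^*$ and unions of colonies. They cost $\sigma_*+o(L)$. Here the landscape of a colony is determined by its set $A^*$ and its states.

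4. Each cell with no seed in $A^*$ has a *root link*, from the first seed of its first call to the first seed of that call's colony. Its cost is $\log|G_*|+o(L^2)$, with $G_*$ taken just before the call. We record this cost, rounded up.

There are $O(L^{2.1})$ explorations, $O(N/K)$ steps of type (II), and $O(N/J)$ merges and unions. With (3.4), the record has length
$$O\big(N\log n+L^{2.1}J^2K^{-1}\log n+NRK^{-1}\log n+NL^2J^{-1}\big)=o(L^4).$$

Discard each link whose ends are joined by earlier links. The remaining links form a spanning tree. Define the *gain* of a link of cost $c$ to be $L-c$, and let $\Gamma$ be the total gain of the tree. The record determines $\Gamma$. Given the record, the seeds are determined by the position of one of them and one candidate for each tree link. So the probability that $A$ contains a configuration with this record is at most $2^{n-\Gamma}$.

It remains to bound $\Gamma$. Partition the seeds into the lonely cells and the rest, which we call the *main part*. Only root links join different parts. Suppose a part has $r$ tree links other than root links, of which $r_s$ are short or have scale at most $s$. Checking each type of link shows that together they gain at least
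$$\varepsilon L\Big(\frac r2+\sum_sr_s\Big).\tag{3.5}$$

**Claim 3.6.** *Without its root link, a lonely cell with $k$ calls gains at least $(1-O(\varepsilon))f(k)L^2$.*

*Proof.* Each certificate is connected by links of its scale. So Claim 3.5 gives $r_s\ge k(s-1)/3-k$. If $k=1$, then $n_2=0$ and $r_s\ge(s-1)/2-1$. By (3.5), this settles all $k\ne2$.

Let $k=2$, and put $E_s=C_1^s\cup C_2^s\cup\tilde C^s$. Call the components of the short links *groups*. Give a group of $m$ seeds weight $w=4$ if $m=1$, and $w=9m/2$ otherwise. Adding the inequalities of Claim 3.5 and Lemma 3.4, the groups meeting $E_s$ have total weight at least $3s-2$.

Links of scale $s$ connect $E_s$ into at most three components. So $r_s+3$ is at least the number of short links plus the number of groups meeting $E_s$. Let $uL$ be the least scale $s$ at which a given group meets $E_s$. Up to a total error of $3L$, this group contributes to (3.5) a non-negative amount that is at least
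$$(m-u-3\varepsilon m)L\ge w(\psi(u)-\varepsilon)L,\qquad\text{where }\psi(u)=\min\Big\{\frac{1-u}4,\frac{2-u}9\Big\}.$$
Since $\psi$ is decreasing, the gain is at least
$$3\varepsilon L^2\sum_s\big(\psi(s/L)-\varepsilon\big)-O(L)=\Big(3\int_0^1\psi(u)\,du-O(\varepsilon)\Big)L^2=\Big(\frac{11}{30}-O(\varepsilon)\Big)L^2.\qquad∎$$

*Proof of Theorem 1.1(a).* Let $F_s$ consist of the seeds inserted at scale $s$ and the certificates of all absorptions at scale $s$, other than those coming from lonely cells. It lies in the main part, and the links of scale $s$ connect it into $O(L^{2.1})$ components. Put $v=\min_s3|F_s|/s$.

By Claim 3.5, a cell with more than $\omega$ calls has $\Omega(\omega L)$ seeds. So the root links of such cells cost $o(L^4)$ in total. By (3.5), the main part therefore gains at least $(1-\delta)vL^2/6-o(L^4)$.

Consider a lonely cell with $k$ calls, and let $\log|G_*|=hL^2$ just before its first call. We had not yet stopped, so $h<\frac14-\delta\le(1-4\delta)f(k)$. Since $\varepsilon$ is much smaller than $\delta$, Claim 3.6 gives two lower bounds on the gain of the cell with its root link included. It is at least $\delta$ times the gain without the root link, and it is at least
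$$(1-\delta)(f(k)-h)L^2\ge(1-\delta)\,k\,g(h)L^2.$$

If the first condition in (3.3) holds, the first bound and (3.5) give $\Gamma\ge\delta\varepsilon LN/2-o(L^4)\ge L^4$.

Suppose the second condition holds. Number the calls in lonely cells chronologically as $1,\dots,m$. Applying (3.1) with the sets $F_s$, the cell containing call $j$ has $hL^2\le v+j+o(L^2)$. In the same way, $(\frac14-\delta)L^2\le v+m+o(L^2)$. Since $g$ is decreasing and $0\le g\le\frac16$,
$$\Gamma\ge(1-\delta)L^2\Big(\frac v6+\sum_{j\le m}g\Big(\frac{v+j}{L^2}+o(1)\Big)\Big)-o(L^4)\ge(1-\delta)L^4\int_0^{1/4-\delta}g(x)\,dx-o(L^4).$$

We have $n\le(\alpha+\xi)^{-4}L^4$. By (1.1), if $\delta$ is small enough, then $\Gamma-n=\Omega(L^4)$ in both cases. A union bound over the $2^{o(L^4)}$ records completes the proof. ∎

## 4. The upper threshold: Proof of Theorem 1.1(b)

Identify $Q^j$ with the subcube in which only the first $j$ coordinates vary, and put $M=\lceil2L\rceil$. The following lemma is proved in Section 6.

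**Lemma 4.1.** *Let $k\in\{1,2,3\}$, and suppose $Q^{M+4}\times\{0\}$ is infected. With probability at least $2^{-f(k)L^2-O(L)}$, the seeds in $Q^{M+4}\times Q^k$ then infect all of $Q^M\times Q^k$.*

*Proof of Theorem 1.1(b).* Whp every subcube of dimension $M$ contains a seed, since the failure probability is at most $3^n\exp(-2^L)$. On this event, if $Q^m\times\{0\}$ and $Q^M\times Q^k$ are infected, then so is $Q^m\times Q^k$. To see this for $k=1$, add the directions of $Q^m$ one at a time. Each new face contains a seed, and all its vertices already have two infected neighbours. Larger $k$ follow by induction.

For $m\ge M+4$, let $\mathcal G(m,k)$ be the event that Lemma 4.1 succeeds on some translate of $Q^{M+4}$ in $Q^m$, with new directions $m+1,\dots,m+k$. The translates give independent trials, so
$$\mathbb P[\mathcal G(m,k)]\ge1-\exp\big(-2^{m-f(k)L^2-O(L)}\big).\tag{4.1}$$
For the best $k\le3$, this is at least $2^{-kg(m/L^2)L^2-O(L)}$.

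The subcube $Q^{M+4}$ is infected if all its vertices of weight at most two are seeds, which has probability $2^{-O(L^3)}$. Starting there, require the events $\mathcal G(m,k)$ in succession, with the best $k$, until $m\ge L^2$. By Harris's inequality and (1.1), all these increasing events hold with probability at least
$$2^{-\frac{187}{7200}L^4-O(L^3)}.$$
There are $2^{n-O(L^2)}$ disjoint subcubes in which to try this. If $L=\alpha n^{1/4}-\log c_0$ with $c_0$ large, then whp some trial succeeds.

Finally, by (4.1) and a union bound, whp the analogue of $\mathcal G(m,1)$ holds for every subcube of dimension $m\ge L^2$ and every further direction. So the infected subcube grows to $Q^n$. ∎

## 5. Proofs of auxiliary results for the lower threshold

### 5.1. A criterion for rigidity

The first step of the next proof differentiates a relation at a generic point. This idea comes from the theory of global rigidity; see [9].

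**Lemma 5.1.** *Let $\dim V=d\ge s+\varepsilon L/2$ and $\dim(V\cap\mathbb R^S)\ge d-2$. If $\dim\mathcal D_i|_V\le3d/\omega$ for all $i\in S$, then $\mathbb R^S$ is rigid for $\mathcal D$.*

*Proof.* For a set $P$ of indices, let $E(P)\subseteq V^*$ be the restriction to $V$ of
$$\Big\{u\in U^*:\ uU^*\subseteq\mathcal D+\sum_{a\in P}\theta_aU^*\Big\}.$$
The solutions $\lambda$ of $\sum_{a\le s}\theta_a\lambda_a\in\mathcal D$ have a basis whose entries are rational functions of the coefficients of $\theta$. Differentiate this relation with respect to the coefficient of a coordinate form $u$ in $\theta_a$. Since $\mathcal D$ is rational, we obtain $u\lambda_a\in\mathcal D+I_s$. So every solution has $\lambda_a|_V\in E([s])$.

Put $r=\lfloor(d-s)/10\rfloor=\Omega(d)$. For $|P|=j\le s+r$, genericity lets us write $\dim E(P)=j+\varphi(j)$. We claim that $\varphi(j)<r$.

Otherwise there is an $r$-dimensional $V_1\subseteq V\cap\bigcap_{a\in P}\ker\theta_a$ with $E(P)|_{V_1}=V_1^*$. Choose $S_0\subseteq S$ of size $d-2$, and an $r$-dimensional $V_2\subseteq\mathbb R^{S_0}\cap\bigcap_{a\in P}\ker\theta_a$ with $V_1\cap V_2=0$. Multiplying the forms that define $E(P)$ by forms vanishing on $V_1$ gives all bilinear forms on $V_2\times V_1$. So the restriction of $\mathcal D$ to $\mathbb R^{S_0}\times V$ has dimension at least $r^2$. By hypothesis its dimension is at most $3d^2/\omega<r^2$, which proves the claim.

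A proper subspace of $V^*$ that is defined without $\theta_a$ does not contain $\theta_a|_V$. Hence $\varphi$ is non-decreasing, and $\varphi(j)=\varphi(j-1)$ for some $s<j\le s+r$. Then
$$E:=E([j])=E([j]\setminus\{a\})\oplus\mathbb R\theta_a\qquad\text{for every }a\le j.$$
Let $\chi_a:E\to\mathbb R$ be the coefficient of $\theta_a$ in this decomposition, so that $\chi_a(\theta_c)=0$ for $c\ne a$. If $\mathcal U\subseteq V^*$ is rational and has dimension at most $r$, then $E([j]\setminus\{a\})+\mathcal U$ is proper. It therefore avoids $\theta_a$, and so $\chi_a$ vanishes on $E\cap\mathcal U$.

Now let $q=\sum_{a\le s}\theta_a\lambda_a\in\mathcal D$, and put $M_{ac}=\chi_a(\lambda_c|_V)$. For $i\in S$, the form
$$2q(b_i,\cdot)=\sum_{c\le s}\big(\theta_c(b_i)\lambda_c+\lambda_c(b_i)\theta_c\big)$$
restricts to an element of $E\cap\mathcal D_i|_V$. Applying $\chi_a$ shows that $\lambda_a+\sum_cM_{ac}\theta_c$ vanishes on $\mathbb R^S$. Its restriction to $V$ thus lies in a rational space of dimension at most two. Applying $\chi_c$ gives $M_{ca}+M_{ac}=0$. Hence $q$ vanishes on $\mathbb R^S$. ∎

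### 5.2. Proof of Lemma 3.2

Call a subset *large* if its relative density is $2^{-O(K\log^2n)}$, which is $2^{-o(L)}$.

Let $r$ be an increasing set function with values in $\{0,\dots,n^3\}$. A set $Y$ is *$(a,\eta)$-stable* if every subset $Y'$ of density at least $a$ has $r(Y')\ge(1-\eta)r(Y)$. Passing repeatedly to a violating subset, we find in any non-empty set a stable subset of density at least $a^{O(\eta^{-1}\log n)}$.

**Lemma 5.2.** *Let $Y\neq\emptyset$, and let $P_y\ni y$ be a set of vertices for each $y\in Y$. There are a large $Y'\subseteq Y$, a vertex $x^*$ and a set $S\subseteq[n]$ with the following properties. Every $y\in Y'$ agrees with $x^*$ outside $S\cup\operatorname{dir}(P_y)$, and $P=\bigcup_{y\in Y'}P_y$ satisfies*
$$\dim\mathcal D_i|_{\Lambda(P)}\le\frac3K\dim\mathcal F|_P\qquad\text{for all }i\in S.$$

*Proof.* Let $r(Y)$ be the rank of $\mathcal F$ on $\bigcup_{y\in Y}P_y$. We may assume that $Y$ is $(\frac1{2n},\frac1K)$-stable. For $b\in\{0,1\}$, let $Y_{i,b}$ be the set of $y$ such that $x_i=b$ throughout $P_y$. Let $S$ be the set of $i$ for which both $Y_{i,0}$ and $Y_{i,1}$ have density at least $\frac1{2n}$. For each $i\notin S$, delete the smaller of them. The remaining set $Y'$ contains at least half of $Y$, and the surviving values define $x^*$.

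Let $i\in S$. The functions $x_iu(\ell_x)$ with $u\in\mathcal D_i$ lie in $\mathcal F$ and vanish on $P_y$ for $y\in Y_{i,0}$. By stability, their rank on $\bigcup_{y\in Y}P_y$ is at most $r(Y)/K$. The same holds for the functions $(1-x_i)u(\ell_x)$. Adding, we get $\dim\mathcal D_i|_{\Lambda(P)}\le2r(Y)/K\le3r(Y')/K$. ∎

*Proof of Lemma 3.2.* Among the extensions with no larger $\Pi$ that satisfy the condition on components, choose a maximal one. We show that it is tame.

By maximality it is *saturated*, meaning that all rigid spaces are null. By (2.2), $X$ is closed. By Lemma 2.4(a), $\Lambda(G)+\mathbb R^H$ is null. Adding to $G$, $W$ and $X$ all translates of $G$ in the directions of $H$ does not increase $\Pi$. So $G$ is a union of subcubes with direction set $H$.

Suppose $G\ne\emptyset$. The space $\mathcal D_i|_{\Lambda(G)}$ is zero for $i\in H$. For $i\notin H$ it has codimension less than $s$, since otherwise $b_i$ would be attached to $\Lambda(G)$. So, in any saturated state,
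$$\mathcal F|_G\text{ is a subspace of codimension at most }zs\text{ in }\operatorname{span}\{\zeta(x)u(\ell_x):\zeta\in\Xi,\ u\in U^*\}.\tag{5.1}$$
From $\Pi=O(L^3)$ and Lemma 2.4(c) we obtain
$$z=O(\omega^6),\qquad\dim\mathcal F|_W\le\mu+z\dim\Lambda(G)=O(L^2\omega^6).\tag{5.2}$$

*Step 1: the subcubes of $G$ are far apart.* Suppose two vertices of $G$ differ in a set $S\not\subseteq H$ of at most $\Delta$ directions. Making $\Lambda(G)+\mathbb R^S$ null costs at most $s\Delta$. Afterwards $\Xi$ no longer separates the two vertices, so $z$ decreases. Hence $\Pi$ decreases, a contradiction.

*Step 2: $|X\setminus W|\le2^{O(K\log^2n)}$.* Let $r(Y)$ be the rank on $Y$ of the functions $\phi\in\mathcal F$ that vanish on $W$. If the claim fails, there is a $((2n)^{-K},\frac12)$-stable set $Y_0\subseteq X\setminus W$ with $|Y_0|\ge(2n)^K$.

Any set of at least two vertices is split by some coordinate into two parts of density at least $\frac1{2n}$. Otherwise more than half of its elements would equal the coordinatewise majority. Use such splits $K$ times to define $Y_a=\{x\in Y_{a-1}:x_{i_a}=0\}$.

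The functions $x_{i_a}(t-i_a)\phi(x)$ lie in $\mathcal F_2$ and vanish on $W\cup Y_a$. By stability they have rank at least $r(Y_0)/2$ on $Y_{a-1}\setminus Y_a$. So moving $Y_0$ into $W$ decreases $\nu$ by at least $Kr(Y_0)/2$, while $\mu$ increases by $r(Y_0)$. This does not increase $\Pi$, a contradiction.

*Step 3: every subcube $B\subseteq X$ of dimension at least $R$ lies in $G$.* Suppose not. Add $B$ to $G$ and $W$, and make $\Lambda(G)+\Lambda(B)$ null. This costs at most $s^2$, increases $z$ by at most two and does not increase $\nu$. It decreases $\mu$ by at least $r$, the rank on $B\cap W$ of the functions in $\mathcal F$ that vanish on $G$. By maximality $\Pi$ increases, so $r<R/2$.

By Step 2, $\dim\Lambda(B\cap W)\ge R$. Considering linear forms that vanish on $\Lambda(G)$, we deduce that $\dim(\Lambda(G)\cap\Lambda(B))>R/2\geq s$. So the sum of these spaces was already null, and it is $z$ that increases.

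Thus the new $\Xi$ contains a function $\zeta$ that is zero on $G$ and one on $B$. Applying (5.1) to the new state and the functions $\zeta(x)u(\ell_x)$ gives $r\ge R-(z+2)s>R/2$, a contradiction.

*Step 4: $|T(X)|\le2^{\sigma_s}$.* Suppose not. By Step 2 there are directions $i\neq j$ and a set $Y\subseteq W$, of size $2^{\sigma_s-o(L)}$, with $i,j\notin\operatorname{dir}(Y)$ and
$$y+e_i\in T(X),\qquad y+e_i+e_j\in W\qquad\text{for all }y\in Y.$$
For $Y'\subseteq Y$, put $d(Y')=\dim\Lambda(Y')$ and $D(Y')=\dim\mathcal F|_{Y'}$. Call $Y'$ *balanced* if $\dim\mathcal D_l|_{\Lambda(Y')}\le3D(Y')/K$ for all $l\in\operatorname{dir}(Y')$. By Lemma 5.2 with $P_y=\{y\}$, every non-empty set has a large balanced subset. We claim that
$$D(Y')>d(Y')K/\omega\qquad\text{for every large balanced }Y'\subseteq Y.\tag{5.3}$$

If (5.3) fails, then $V=\mathbb R^{\operatorname{dir}(Y')}$ is rigid by Lemma 5.1, and hence null. Fix $y\in Y'$ and $t\in\{0,-1\}$. For $y'\in Y'$ and $q\in\mathcal D$, expanding $q$ at $\ell_{y'}(t)$ gives $q(\ell_y(t),\ell_{y'}(t)-\ell_y(t))=0$. These differences span at least $s$ dimensions of $V$, so $\ell_y(t)$ is attached to $V$. The same holds for $\ell_{y+e_i+e_j}(t)$.

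These four vectors therefore span a null space, and it contains $b_i$ and $b_j$. So $\mathcal D\subseteq\mathcal D(\{y+e_i\})$. Adding $y+e_i$ to $W$ and $X$ does not increase $\nu$, and by (2.2) it does not change $\mu$. This contradicts maximality and proves (5.3).

Take a large balanced $Y_1\subseteq Y$. By (5.2) and (5.3), $d(Y_1)\le L^{1.1}$. We next find a large subset whose directions can be made null cheaply.

Let $X_0$ consist of $X\setminus W$ and one vertex from each component of $X$. For $y\in Y_1$, grow a connected set $P_y\subseteq X$ from $y$, one vertex at a time, until it meets $X_0$ or has $L^{1.2}$ directions. We claim there are a large $Y_2\subseteq Y_1$, a vertex $x^*$, a set $S$ and a space $V$ such that

- every $y\in Y_2$ agrees with $x^*$ outside $S\cup\operatorname{dir}(P_y)$;
- $s\le\dim V\le L^{1.2}+2$, and $V+\mathbb R^S$ is rigid once $V$ has been made null.

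If at least half of the sets $P_y$ meet $X_0$, then by Step 2 a large family of them share a vertex $x^*$. Take $S=\emptyset$ and any $V$ of dimension $s$. Otherwise apply Lemma 5.2 to those $P_y$ that avoid $X_0$, and let $V=\Lambda(P_y)$ for one $y\in Y_2$. These sets lie in $W$, so (5.2) gives $\dim\mathcal D_l|_V\le L^{1.1}$ for $l\in S$. As $\dim V=L^{1.2}+2$, each such $b_l$ is attached to $V$. This proves the claim.

Let $S'$ be the set of directions that lie in $\operatorname{dir}(P_y)$ for at least a fraction $L^{-0.2}$ of the $y\in Y_2$. Then $|S'|\le L^{1.4}$. Since $d(Y_2)\le L^{1.1}$, the coordinates outside $S\cup S'$ are determined on $Y_2$ by at most $L^{1.1}$ of them. By Markov's inequality, at least half of the $y\in Y_2$ differ from $x^*$ in at most $2L^{0.9}$ of these.

Hence there is a large balanced $Y_3\subseteq Y_2$ with $\operatorname{dir}(Y_3)\subseteq S\cup S'$. By Lemma 2.4(b), making $\Lambda(Y_3)+\mathbb R^{\operatorname{dir}(Y_3)}$ null costs $O(L^{2.4})$. Do this, and then saturate the state at no cost.

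For every $l$, either $x_l$ is constant on $Y_3$ or the new $\mathcal D_l$ vanishes on $\Lambda(Y_3)$. So the new $\mathcal F$ has rank $d(Y_3)$ on $Y_3$, and $\dim\mathcal F|_W$ has decreased by at least $D(Y_3)-d(Y_3)$. If $z$ has not decreased, then by (5.1) and (5.3) the value of $\mu$ has decreased by at least
$$D(Y_3)-d(Y_3)-zs=\Omega(L^2/\omega^2).$$
In either case the last three terms of $\Pi$ have decreased by at least $L^3/\omega^6$, which exceeds the cost. This contradiction completes Step 4. ∎

### 5.3. Proof of Lemma 3.3

Let $\operatorname{rk}(Y)$ be the dimension of the span of the tensors $\ell_y(t)^{\otimes2}$ with $y\in Y$ and $t\in\mathbb R$. By (2.2), $Y$ and $[Y]$ give the same span, so $\operatorname{rk}([Y])\le3|Y|$. We use the following weak form of the bound of Nie and Wang [15]:
$$|Y|\le(n+1)2^{\sqrt{2\operatorname{rk}(Y)}}.\tag{5.4}$$

To prove it, order the multilinear monomials by degree and then lexicographically. Those that are not combinations of earlier ones on $Y$ form a basis of the functions on $Y$. This basis is closed under taking divisors and has at most $\operatorname{rk}(Y)$ members of degree two. So its members are cliques in a graph with at most $\operatorname{rk}(Y)$ edges. Such a graph is $\sqrt{2\operatorname{rk}(Y)}$-degenerate, which gives (5.4).

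By (5.4), any $2J+1$ vertices have a closure of size $2^{o(L)}$. So $B\ne\emptyset$. Now delete the coordinates in $\operatorname{dir}(B)$. Preimages of closed sets are closed, so the image of $[B\cup C]$ has size $2^{o(L)}$. Hence some translate $B'\ne B$ of $B$ contains a set $Y\subseteq Z_B(C)$ of size $2^{\sigma_s-o(L)}$.

Let $i$ be a direction separating $B'$ from $B$. Let $E$ be the set of endpoints, on the side of $B'$, of the edges of $[B\cup C]$ in direction $i$. Then $Y\subseteq[C\cup E]$. So the tensors of $Y$ lie in $\operatorname{Sym}^2\Lambda(B')$, and also in the sum of $\operatorname{Sym}^2\Lambda(E)$ and a space of dimension at most $3|C|$. With $d=\dim(\Lambda(E)\cap\Lambda(B'))$, this gives
$$\operatorname{rk}(Y)\le\binom{d+1}2+3|C|.$$
By (5.4), $d\ge\sigma_s-o(L)\ge s+2$. Thus $\Lambda(E)\cap\mathbb R^{\operatorname{dir}(B)}$ has dimension at least $s$. By (2.3), $b_i$ is attached to $\Lambda(B)$, and Lemma 2.4(a) applies. ∎

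### 5.4. Proof of Lemma 3.4

Write $Q^n=Q^{n-2}\times Q^2$ with $B=Q^{n-2}\times\{00\}$. We use two kinds of subcube of $Q^{n-2}$. A *box* stands for its copies in all four layers and has weight equal to its dimension plus $2$. A *piece* stands for its copy in layer $11$ and has weight equal to its dimension plus $\frac32$.

Start with a one-point box for each element of $C$ in layer $10$ or $01$, and a one-point piece for each element in layer $11$. Repeatedly apply the first available rule:

1. merge two subcubes at distance at most one;
2. merge two boxes at distance two;
3. merge three subcubes that have a common neighbour.

The result of a merge is the smallest subcube containing its inputs, and it is a box if one of them is. The dimension exceeds the sum of the old dimensions by at most $1$, $2$ or $3$, respectively. So no rule increases the total weight, and the first decreases it by at least $\frac12$.

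At the end, $B$ together with the boxes and pieces forms a closed set. Indeed, an outside vertex in layer $11$ has at most two neighbours in this set, by rule 3. An outside vertex in layer $10$ or $01$ has at most one neighbour in it besides its neighbour in $B$, by rules 1 and 2. Hence some final subcube has dimension at least $\sigma_s-\log(6J)$.

Call the elements of weight $1$ in the statement *isolated*. Each started with an excess weight of $\frac12$, which we must recover. Consider the first merge of each isolated element of the final subcube; no two of them share it. If it uses rule 1, it recovers the excess.

If it uses rule 3, the other two inputs are not both boxes. By isolation, any piece among them has dimension more than $2K-2$, and so was built from at least $K$ elements. The merge therefore reduces the number of pieces built from at least $K$ elements. This can happen at most $|C|/K=o(L)$ times.

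So the total weight in the statement is at least $\sigma_s-o(L)\ge s$. ∎

## 6. Proof of the auxiliary result for the upper threshold

*Proof of Lemma 4.1.* Call the sets $Q^{M+4}\times\{w\}$ *layers*. We impose $O(L)$ increasing requirements and multiply their probabilities, using Harris's inequality.

First require all vertices of $Q^1\times Q^k$ to be seeds, which has probability $2^{-O(L)}$. A given translate of $Q^j$ in a given layer contains a seed with probability at least $\frac12\min\{1,2^{j-L}\}$. Note also that a subcube all of whose vertices have two infected neighbours outside it fills as soon as one of its vertices is infected.

*The case $k=1$.* For even $j\le M$, require a seed in $Q^j+e_{j+1}+e_{j+2}$ in layer $1$. This layer follows the $2$-neighbour rule, and the seeds span it sequentially as in [2, 13], at least up to $Q^M$. The probability is $2^{-L^2/4-O(L)}$.

*The case $k=3$.* Each seed is used twice, as in the recursive construction of Morrison and Noel [14]. For $0\le j\le M$, require a seed in $Q^j+e_{j+1}+e_{j+2}$, in layer $110$ if $j$ is even and in layer $101$ if $j$ is odd. The probability is $2^{-L^2/2-O(L)}$.

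Suppose $Q^{j+1}$ is infected in layer $100$. The vertex of this layer adjacent to the $j$-th seed has three infected neighbours, so $Q^{j+2}$ fills. Thus layer $100$ fills up to $Q^{M+2}$.

Layers $110$ and $101$ then follow the $2$-neighbour rule, and their own seeds fill them at least up to $Q^M$. Each of the layers $010$, $001$, $011$, $111$ in turn has two filled neighbouring layers and an infected vertex, so it fills up to $Q^M$ too.

*The case $k=2$.* Suppose $Q^j\times Q^2$ is infected. If a vertex of $Q^j+e_{j+1}$ in layer $11$ is infected, then layers $10$, $01$ and $11$ fill up to $Q^{j+1}$, in that order.

While $j\le L/5$, require that for some $x\in Q^j$ both $x+e_{j+1}+e_{j+2}$ and $x+e_{j+1}+e_{j+3}$ are seeds in layer $11$. This has probability at least $2^{j-2L-1}$. Then $x+e_{j+1}$ becomes infected in layer $11$, and three applications of the previous observation fill $Q^{j+3}\times Q^2$.

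While $L/5<j<M$, require a seed in $Q^j+e_{j+1}+e_{j+2}$ in layer $10$, and seeds in $Q^j+e_{j+1}+e_{j+3}$ and $Q^j+e_{j+2}+e_{j+4}$ in layer $11$. The first seed gives layer $10$ two new directions, and the other two give it one each. Layer $11$ then follows the $2$-neighbour rule, so its two seeds give it all four directions. Finally layer $01$ fills, and $Q^{j+4}\times Q^2$ is infected.

The negative logarithm of the probability of all these requirements is at most
$$\Big(\frac13\int_0^{1/5}(2-u)\,du+\frac34\int_{1/5}^1(1-u)\,du\Big)L^2+O(L)=\frac{11}{30}L^2+O(L).\qquad∎$$

## 7. Concluding discussion

Theorem 1.1 shows that $\log(1/p_c(Q^n,3))-\alpha n^{1/4}$ is bounded from below and is $o(n^{1/4})$. Much more is known for $r=2$ [5, 8].

**Problem 7.1.** Determine the second term of $\log(1/p_c(Q^n,3))$.

For larger $r$, sections of degree $r-1$ are still available. One would need an analogue of Lemma 3.2, as well as the optimal ways for several directions to grow together.

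**Problem 7.2.** For fixed $r\ge4$, show that $n^{-1/2^{r-1}}\log(1/p_c(Q^n,r))$ converges, and find its limit.

For $r=2$, passing from the hypercube to a Hamming graph changes the leading term only through the base of the logarithm [13]. We expect the same here.

**Conjecture 7.3.** For every fixed $k\ge3$, we have $-\log_kp_c(\square_{i=1}^nK_k,3)=(\alpha+o(1))n^{1/4}$.
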